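# Minimax rates for multidimensional diffusions observed at low frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** A reflected diffusion in a bounded domain of $\mathbb R^d$ is observed $n$ times at a fixed time step. We determine the minimax $L^2$ rates for its coefficients in every dimension, extending the one-dimensional theorem of Gobet, Hoffmann and Reiß. For a diffusion coefficient in $H^s$ and a drift in $H^{s-1}$, the rates are $n^{-s/(2s+2+d)}$ for a scalar diffusivity and $n^{-(s-1)/(2s+2+d)}$ for the drift. When $d\ge2$, a general diffusion matrix has the strictly slower rate $n^{-s/(2s+4+d)}$. The results cover reversible diffusions at any time step, and non-reversible ones under a no-aliasing condition that cannot be dropped. The estimators are based on Lacour's regression contrast and adapt to $s$ without logarithmic loss.

## 1. Introduction and results

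### 1.1 The model

Let $O\subset\mathbb R^d$ be a bounded connected open set with smooth boundary and unit normal $\nu$. A parameter $\theta=(a,\mu,v)$ consists of a field $a$ of symmetric positive definite matrices, a probability density $\mu$, and a vector field $v$ with $\operatorname{div}(\mu v)=0$ in $O$ and $v\cdot\nu=0$ on $\partial O$. It defines the generator
$$
Lu=\mu^{-1}\operatorname{div}(\mu a\nabla u)+v\cdot\nabla u=a:\nabla^2u+b\cdot\nabla u,\qquad b=\mu^{-1}\operatorname{div}(\mu a)+v,
$$
with boundary condition $\nu\cdot a\nabla u=0$.

The associated process solves $dX_t=b\,dt+(2a)^{1/2}dW_t$ with conormal reflection, and has invariant density $\mu$. Every smooth elliptic diffusion with conormal reflection has this form. It is reversible when $v=0$. We call $\theta$ *isotropic* if $a=fI$ for a scalar function $f$.

Fix $D>0$. We observe $Y_i=X_{iD}$, $0\le i\le n$, with $X_0\sim\mu$. Write $P_t=e^{tL}$ and $P=P_D$. For $s>2+d/2$, let $\Theta(s,R)$ be the set of parameters with
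$$
\|a\|_{H^s}+\|\mu\|_{H^s}+\|v\|_{H^{s-1}}\le R,\qquad a\ge I/R,\qquad \mu\ge 1/R .
$$
As in [6], the loss is $\|\cdot\|_K=\|\cdot\|_{L^2(K)}$ for an arbitrary compact $K\subset O$.

### 1.2 Best previous results

For $d=1$ and $s>1$, Gobet, Hoffmann and Reiß [6] proved that the minimax rates are $n^{-s/(2s+3)}$ for $a$ and $n^{-(s-1)/(2s+3)}$ for $b$. Their inversion formula is specific to one dimension.

For $d\ge2$, Nickl [15] studied $L=\operatorname{div}(f\nabla\cdot)$ on a convex domain, with $f$ known near the boundary and $s>\max(2+d/2,\,2d-1)$. He obtained optimal rates for the operator $P$. For $f$ itself he obtained a logarithmic rate in general, and the rate $n^{-(s-1)/(2s+2+d)}$ under a hypothesis related to the hot spots conjecture. Alberti, Barnes, Jambhale and Nickl [1] obtained the latter rate without that hypothesis, in $L^1$ loss. The lower bounds in [1, 15] concern $P$, not $f$.

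Algorithms for this model are given in [5]. The different regime $D\to0$ is treated in [9].

To my knowledge, the minimax rates for the coefficients were unknown for every $d\ge 2$, and no rate was known for a matrix-valued $a$ or a non-reversible drift.

### 1.3 New results

Fix $s_0>2+d/2$, $R_0>0$ and $K$. Section 3 defines a constant $c_0=c_0(O,K,s_0,R_0)>0$, which **does not depend on $D$**. Put
$$
\Theta_0=\{\theta\in\Theta(s_0,R_0):\ D\|v\|_\infty\le c_0\}.\tag{1}
$$
For every $D$, this class contains all reversible members of $\Theta(s_0,R_0)$. For every sufficiently small fixed $D$, it is all of $\Theta(s_0,R_0)$. Nothing is assumed known near the boundary.

**Theorem 1 (adaptive upper bounds).** There are estimators $\hat b,\hat a,\hat f$, depending only on the data and on $O,K,D,s_0,R_0$, with the following property. For all $s\ge s_0$ and $R>0$, uniformly over $\theta\in\Theta_0\cap\Theta(s,R)$,
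$$
\mathbb E\|\hat b-b\|_K^2\le Cn^{-\frac{2(s-1)}{2s+2+d}},\qquad 
\mathbb E\|\hat a-a\|_K^2\le Cn^{-\frac{2s}{2s+4+d}},
$$
and, if $a=fI$,
$$
\mathbb E\|\hat f-f\|_K^2\le Cn^{-\frac{2s}{2s+2+d}}.
$$

**Theorem 2 (matching lower bounds).** Suppose $K$ has nonempty interior, $s>2+d/2$ and $\delta>0$. Consider the parameters with $\mu$ uniform, $v=0$, $a\ge I/2$, $a=I$ outside $K$, and $\|a-I\|_{H^s}\le\delta$. For some $c>0$ and all large $n$:

1. Over the isotropic members of this family, the minimax squared risks for $f$ and $b$ are at least $cn^{-2s/(2s+2+d)}$ and $cn^{-2(s-1)/(2s+2+d)}$, respectively.
2. If $d\ge2$, the minimax squared risk for $a$ is at least $cn^{-2s/(2s+4+d)}$, even over the members with $b\equiv0$.

This family lies in $\Theta_0\cap\Theta(s,R)$ when $R_0$ and $R$ are large, so all three rates are minimax. In the model of [1, 15], take $K$ to contain the region where $f$ is unknown. The minimax rate in $L^2(O)$ is then $n^{-s/(2s+2+d)}$, which improves the known rate by a power of $n$.

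**Theorem 3 (sharp stability).** Let $s\ge s_0$, $\theta,\theta'\in\Theta_0\cap\Theta(s,R)$ and $\varepsilon=\|P-P'\|_{L^2\to L^2}$. Then
$$
\|b-b'\|_K\le C\varepsilon^{\frac{s-1}{s+1}},\qquad \|a-a'\|_K\le C\varepsilon^{\frac s{s+2}}.
$$
If both parameters are isotropic, then $\|f-f'\|_K\le C\varepsilon^{s/(s+1)}$. None of these exponents can be increased on the family of Theorem 2.

A condition such as (1) is needed because of aliasing (compare [8] for linear systems). On the unit ball, take $a=I$, $\mu$ uniform and $v=\pm(\pi/D)(-x_2,x_1,0,\dots,0)$. Rotations commute with the Neumann Laplacian, and rotations by $\pi$ and $-\pi$ coincide. So these two drifts, which have $D\|v\|_\infty=\pi$, give the same law for the data.

Our constant $c_0$ is not explicit, and we make no claim about computational cost.

### 1.4 Method

Lacour [12] estimates a transition density with the contrast
$$
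\gamma_n(t)=\frac1n\sum_{i=1}^n\Big[\int t(Y_{i-1},y)^2dy-2t(Y_{i-1},Y_i)\Big].
$$
This turns the problem into a regression with martingale noise, in which the two variables can be resolved at different scales. The derivative of $\gamma_n$ at the transition density of $\theta$, in the direction $\varphi(x)u(y)$, is $-2\langle Z_n^\theta(u),\varphi\rangle$, where
$$
Z_n^\theta(u)=\frac1n\sum_{i=1}^n\big(u(Y_i)-Pu(Y_{i-1})\big)\,\delta_{Y_{i-1}}.\tag{2}
$$

We keep $u$ in one fixed ball of smooth functions and test (2) at all scales in $x$ simultaneously. Among the parameters that pass the test, we select by penalised approximation error, in the spirit of [12] and of Nemirovski's multiscale estimators [14].

The analytic task is to show that these equations control the coefficients at each scale with the smallest possible loss of derivatives. As in [6, 11, 15], we take $u$ from the low spectrum of the generator.

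## 2. Preliminaries

We write $\|\cdot\|$ for the $L^2$ norm. Constants in $\lesssim$ depend only on $O,K,D,s_0,R_0$, and on $s,R$ where these appear. Set
$$
\ell=\lfloor d/2\rfloor+2,\qquad\text{so that}\quad 1+d/2<\ell<s_0 .
$$
We use the standard product rule
$$
\|wg\|_{H^j}\lesssim\|w\|_{H^t}\|g\|_{H^j}\qquad(t>d/2,\ 0\le j\le t).\tag{3}
$$
On $\Theta(s,R)$, the function $1/\mu$ is bounded in $H^s$ and $b$ is bounded in $H^{s-1}$. In particular, $a,\mu,b$ are bounded in $C^{1,\gamma}$ for some $\gamma>0$.

Fix $\chi\in C_c^\infty(O)$ equal to $1$ near $K$.

### 2.1 A multiscale norm

Let $\Pi_N$ be the Fourier projection onto $\{|\xi|\le N\}$ in $\mathbb R^d$. Given $N_0\ge1$ and $\alpha\ge0$, set
$$
\|g\|_{(\alpha)}=\sup_{N\ge N_0}N^{-\alpha}\|\Pi_Ng\|.
$$
Inside this norm, functions on $O$ are extended by zero. As multipliers or test functions, they are extended by a fixed Sobolev extension operator. The norm decreases with $\alpha$, and
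$$
\|\partial_ig\|_{(\alpha+1)}\le\|g\|_{(\alpha)},\qquad \|g\|_{(\alpha)}\le N_0^{-\alpha}\|g\|.\tag{4}
$$

**Lemma 4.** Let $t>\max(\alpha,d/2)$ and $N\ge N_0$. With constants independent of $N$ and $N_0$:

(a) $|\langle g,\varphi\rangle|\lesssim N^\alpha\|g\|_{(\alpha)}\big(\|\varphi\|+N^{-t}\|\varphi\|_{H^t}\big)$.

(b) $\|wg\|_{(\alpha)}\lesssim\|w\|_{H^t}\|g\|_{(\alpha)}$.

(c) $\|\Pi_N(wg)\|\lesssim\|w\|_{W^{1,\infty}}\big(\|\Pi_{2N}g\|+N^{-1}\|g\|\big)$.

(d) If $N\ge N_0^2$, then $\|g\|_{H^{-1}}\lesssim N^{\alpha+1}\|g\|_{(\alpha+2)}+N^{-1}\|g\|$.

*Proof.* (a) The frequencies below $N$ contribute at most $N^\alpha\|g\|_{(\alpha)}\|\varphi\|$. The shell $2^jN<|\xi|\le2^{j+1}N$ contributes at most $(2^{j+1}N)^\alpha(2^jN)^{-t}\|g\|_{(\alpha)}\|\varphi\|_{H^t}$. Sum over $j\ge0$.

(b) Apply (a) to $\varphi=w\psi$, where $\psi=\Pi_N\psi$ and $\|\psi\|=1$. By (3), $\|w\psi\|\lesssim\|w\|_{H^t}$ and $\|w\psi\|_{H^t}\lesssim N^t\|w\|_{H^t}$.

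(c) Let $w_N=w*N^d\eta(N\cdot)$, where $\eta$ is a Schwartz function of integral one with spectrum in the unit ball. Then $\|w-w_N\|_\infty\lesssim N^{-1}\|\nabla w\|_\infty$, and $\Pi_N(w_Ng)=\Pi_N(w_N\Pi_{2N}g)$.

(d) The frequencies below $N_0$ contribute at most $N_0^{\alpha+2}\|g\|_{(\alpha+2)}$, and $N_0^{\alpha+2}\le N^{\alpha+1}$. The dyadic shells between $N_0$ and $N$ give a geometric sum of order $N^{\alpha+1}\|g\|_{(\alpha+2)}$. The remaining frequencies contribute at most $N^{-1}\|g\|$. ∎

### 2.2 The generator

The operator $-L$ on $L^2(\mu)$ is defined by the closed form
$$
\int\big(a\nabla u\cdot\nabla\bar\varphi-(v\cdot\nabla u)\bar\varphi\big)\mu\qquad (u,\varphi\in H^1(O)).
$$
Since $v\cdot\nabla$ is skew-symmetric, the adjoint of $L$ corresponds to $(a,\mu,-v)$. For the same reason, the numerical range of $-L$ lies in
$$
\big\{z:\ \operatorname{Re}z\ge0,\ |\operatorname{Im}z|\le\|v\|_\infty(R_0\operatorname{Re}z)^{1/2}\big\}.\tag{5}
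$$
We use the standard theory of sectorial operators and Riesz projections [10]. Put $T=(1-L)^{-1}$.

**Lemma 5.** Uniformly over $\Theta(s_0,R_0)$:

(a) $T:H^{j-1}\to H^{j+1}$ is bounded for $1\le j\le\ell$.

(b) For each $t>0$, both $P_t$ and its adjoint are bounded from $L^2$ to $H^{\ell+1}$.

(c) The $k$-step transition densities of $(Y_i)$ satisfy $|p_k(x,y)-\mu(y)|\lesssim e^{-ck}$ for $k\ge1$.

(d) In the topology of uniform convergence, $\Theta(s_0,R_0)$ is compact. The operators $T:L^2\to L^2$ and $P:L^2\to H^\ell$ are norm-continuous in $\theta$.

*Proof.* (a) Let $\mathsf a\in H^\ell$ be uniformly elliptic, and suppose that
$$
\int\mathsf a\nabla u\cdot\nabla\varphi=\int (g\varphi+G\cdot\nabla\varphi)\qquad\text{for all }\varphi\in H^1.
$$
We claim that $\|u\|_{H^{j+1}}\lesssim\|g\|_{H^{j-1}}+\|G\|_{H^j}+\|u\|_{H^1}$ for $1\le j\le\ell$. For $j=1$ this is the classical estimate for Lipschitz coefficients.

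For $j\ge2$, induction gives $u\in H^j$. Localise and flatten the boundary. A tangential derivative $\partial u$ (in the interior, any derivative) solves an equation of the same type, with data $\partial g\in H^{j-2}$ and $\partial G-(\partial\mathsf a)\nabla u\in H^{j-1}$. Here we used (3) with $t=\ell-1$. Thus $\partial u\in H^j$. The equation itself then puts the second normal derivative of $u$ in $H^{j-1}$. This proves the claim.

For $u=Tg$, apply the claim successively, with $\mathsf a=\mu a$ and right-hand side $\mu(g-u+v\cdot\nabla u)$.

(b) By (5), the operators $(1-L)^jP_t$ are uniformly bounded on $L^2$ for each $j$. Write $P_t=T^j(1-L)^jP_t$ and use (a).

(c) By (b) and duality, $P_{D/4}$ maps $L^2\to C(\bar O)$ and $L^1\to L^2$. By the Poincaré inequality, $P_t$ contracts centred functions in $L^2(\mu)$ by $e^{-ct}$. Compose these three bounds.

(d) Compactness follows from Sobolev embedding. Continuity of $T$ follows by subtracting the weak formulations. The Cauchy integral for $e^{DL}$ then gives continuity of $P$ on $L^2$. Interpolate with (b). ∎

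## 3. Finitely many modes determine the coefficients

The next lemma gives invariant subspaces of bounded dimension that form a *free map* in the sense of Nash [13]. Pointwise recovery of coefficients from several solutions appears in [2]. Completeness of eigenfunctions is used in [1] to obtain nonvanishing gradients. Here we need second derivatives and non-self-adjoint operators.

**Lemma 6.** There is $\Lambda=\Lambda(O,K,s_0,R_0)$ with the following property. For each $\theta\in\Theta(s_0,R_0)$ there is a vector $u=(u_1,\dots,u_k)^\top$ of $k\le\Lambda$ real functions in the domain of $L$, orthonormal in $L^2(\mu)$, such that
$$
Lu=-Mu\ \text{ for a matrix with }\|M\|\le\Lambda,\qquad \|u\|_{H^{\ell+1}}\lesssim1 .
$$
Moreover, there is a matrix-valued function $\Gamma$ on $\mathbb R^d$, with $\|\Gamma\|_{W^{1,\infty}}\lesssim1$, such that
$$
(g,e)=\Gamma(x)\big(g:\nabla^2u_i(x)+e\cdot\nabla u_i(x)\big)_{i\le k}\tag{6}
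$$
for all $x\in\operatorname{supp}\chi$, all symmetric matrices $g$ and all vectors $e$.

*Proof.* Choose an open $U$ with $\operatorname{supp}\chi\subset U\Subset O$. Let $q$ be a vector of functions in $C_c^\infty(O)$ that agree on $U$ with the monomials $x_i$ and $x_ix_j$, $i\le j$. For a vector $w$ of the same length, define the linear map
$$
J_w(x):(g,e)\mapsto\big(g:\nabla^2w_i(x)+e\cdot\nabla w_i(x)\big)_i .
$$
The map $J_q(x)$ is invertible on $\bar U$: the linear monomials determine $e$, and then the quadratic ones determine $g$. Hence there is $\eta>0$ such that $J_w^{-1}$ is uniformly bounded on $\bar U$ whenever $\|w-q\|_{C^2}<2\eta$.

*Step 1: completeness.* Keldysh's theorem [7, Ch. V, Theorem 8.1] states the following. If $H$ is self-adjoint and belongs to a Schatten class, $S$ is compact, and $H(1+S)$ is injective, then the generalised eigenvectors of $H(1+S)$ have dense span.

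Let $H$ be the operator $T$ for the parameter $(a,\mu,0)$. It is self-adjoint on $L^2(\mu)$, and it belongs to a Schatten class by the min-max principle and Weyl's law. We have $T=H(1+S)$ with $S=v\cdot\nabla T$, which is compact by Lemma 5(a). So the span $\mathcal R$ of the generalised eigenvectors of $T$ is dense in $L^2$. It satisfies $T\mathcal R=\mathcal R$ and is closed under complex conjugation.

The space $\mathcal R$ is also dense in $H^1$. Indeed, by Lax–Milgram, every functional on $H^1$ is obtained by pairing with some $\varphi\in H^1$ in the form of $1-L$. If it vanishes on $T\mathcal R$, then $\varphi\perp\mathcal R$ in $L^2(\mu)$, so $\varphi=0$.

Write $\ell+1=2j+i$ with $i\in\{0,1\}$. Since $q$ is compactly supported, (3) gives $q=T^jg$ with $g=(1-L)^jq\in H^i$. Approximate $g$ in $H^i$ by elements of $\mathcal R$ and apply $T^j$. This approximates $q$ by elements of $\mathcal R$ in $H^{\ell+1}$, and hence in $C^2$.

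*Step 2: uniformity.* Fix $\theta^\circ$, and choose a real $w^\circ$ with entries in $\mathcal R_{\theta^\circ}$ and $\|w^\circ-q\|_{C^2}<\eta$. Choose a circle around $0$ that avoids the spectrum of $T_{\theta^\circ}$. Take it so small that the Riesz projection $E_{\theta^\circ}$, for the spectrum outside the circle, fixes $w^\circ$.

By Lemma 5(d), the corresponding projections $E_\theta$ are defined and norm-continuous near $\theta^\circ$. They have constant finite rank and commute with conjugation. The operators $(1-L_\theta)E_\theta$ are locally uniformly bounded, since they are contour integrals of $z^{-1}(z-T_\theta)^{-1}$. By Lemma 5(a), the $L^2$ and $H^{\ell+1}$ norms are therefore locally uniformly equivalent on the range of $E_\theta$.

As $\theta\to\theta^\circ$, the vector $w=E_\theta w^\circ$ tends to $w^\circ$ in $L^2$ and stays bounded in $H^{\ell+1}$. It therefore converges in $C^2$, and $\|w-q\|_{C^2}<2\eta$ on a neighbourhood of $\theta^\circ$. Finitely many such neighbourhoods cover $\Theta(s_0,R_0)$.

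*Step 3: conclusion.* Let $u$ be a real orthonormal basis of the range of $E_\theta$. Then $Lu=-Mu$ and $w=Cu$ for matrices $M$ and $C$. The quantities $k$, $\|M\|$, $\|C\|$ and $\|u\|_{H^{\ell+1}}$ are uniformly bounded.

The equation $a:\nabla^2u+b\cdot\nabla u=-Mu$ has coefficients and right-hand side bounded in $C^{1,\gamma}$. Interior Schauder estimates [4, Ch. 6] give $\|u\|_{C^3(\bar U)}\lesssim1$. Set $\Gamma=\zeta J_w^{-1}C$, where $\zeta\in C_c^\infty(U)$ equals $1$ on $\operatorname{supp}\chi$. ∎

The time step played no role in this proof. We define the constant in (1) by
$$
c_0=(R_0\Lambda)^{-1/2}.
$$

## 4. Stability at every scale

In this section $\theta,\theta'\in\Theta_0$ and $\alpha\in\{0,d/2\}$. Constants do not depend on $N_0$. Put
$$
\varepsilon_\alpha=\sup_{\|u\|_{H^\ell}\le1}\|(P-P')u\|_{(\alpha)}+\|\mu-\mu'\|_{(\alpha)}.
$$

The next lemma replaces the self-adjoint pseudo-linearisation identity of [15]. It allows $L$ and $L'$ to have different boundary conditions.

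**Lemma 7.** Let $u$ and $M$ be given by Lemma 6 for $\theta'$, and set
$$
F=\chi\big((a-a'):\nabla^2u+(b-b')\cdot\nabla u\big).
$$
Then $\|F\|_{(\alpha+2)}\lesssim\varepsilon_\alpha$.

*Proof.* On $L^2(\mu;\mathbb C^k)$, let $A=-D(L+M)$, where $L$ acts componentwise and so commutes with $M$. Since $P'u=e^{-DM}u$,
$$
\rho:=(e^{-A}-1)u=e^{DM}(P-P')u,\qquad\text{so}\qquad\|\rho\|_{(\alpha)}\lesssim\varepsilon_\alpha .
$$
Let $\mathcal L=a:\nabla^2+b\cdot\nabla$ be the differential expression, without boundary condition. Since $u=e^{-A}u-\rho$, and $e^{-A}u$ lies in the domain of $A$,
$$
F=\chi(\mathcal L+M)u=-D^{-1}\chi Ae^{-A}u-\chi(\mathcal L+M)\rho.\tag{7}
$$

*The second term.* Write $\chi\mathcal L\rho=\chi\mu^{-1}\operatorname{div}(\mu a\nabla\rho)+\chi v\cdot\nabla\rho$. Since $s_0>\alpha+2$, Lemma 4(b) and (4) give $\|\chi(\mathcal L+M)\rho\|_{(\alpha+2)}\lesssim\varepsilon_\alpha$.

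*The first term.* By (5) and (1), a point $z$ in the numerical range of $-L$ or $-L'$ satisfies $D|\operatorname{Im}z|\le(\operatorname{Re}z/\Lambda)^{1/2}$. The matrix $M^\top$ represents a restriction of $-L'$ in an orthonormal basis. So the numerical range of $M$ lies in $\{0\le\operatorname{Re}z\le\Lambda,\ D|\operatorname{Im}z|\le1\}$.

Consequently, for each $x+iy$ in the numerical range of $A$, there is $w\ge0$ with $x\ge Dw-D\Lambda$ and
$$
|y|\le(w/\Lambda)^{1/2}+1\le\frac w{2\Lambda}+\frac32\le2+\frac x{2D\Lambda}.
$$
This region lies inside the sector $\Sigma=\{x+iy:|y|\le5+x/(D\Lambda)\}$, at a positive distance from $\partial\Sigma$. Thus $\Sigma$ contains the spectrum of $A$, and the resolvent of $A$ is uniformly bounded on $\partial\Sigma$.

Since $5<2\pi$, the function
$$
\Phi(z)=\frac z{2\sinh(z/2)}
$$
is holomorphic near $\Sigma$, and it decays exponentially there. The Cauchy integral over $\partial\Sigma$ gives $\|\Phi(A)\|\lesssim1$. The identity $-ze^{-z}=\Phi(z)e^{-z/2}(e^{-z}-1)$ yields
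$$
-Ae^{-A}u=\Phi(A)e^{-A/2}\rho,\qquad\text{so}\qquad\|Ae^{-A}u\|\lesssim\|P_{D/2}\rho\|.
$$

If $\|\varphi\|\le1$, then $\mu P_{D/2}^*\varphi$ is bounded in $H^\ell$ by Lemma 5(b). Duality and Lemma 4(a) with $N=N_0$ give $\|P_{D/2}\rho\|\lesssim N_0^\alpha\varepsilon_\alpha$. By (4), the first term of (7) has $\|\cdot\|_{(\alpha+2)}$ norm $\lesssim N_0^{-2}\varepsilon_\alpha$. ∎

Let $\tau_N(g)=\|(1-\Pi_N)(\chi g)\|$, and define the approximation errors
$$
B_N(\theta)=\tau_N(a)+\tau_N(\mu)+N^{-1}\tau_N(b),\qquad \widetilde B_N(\theta)=\tau_N(a)+\tau_N(b).
$$
Both are nonincreasing in $N$. On $\Theta(s,R)$,
$$
B_N\lesssim N^{-s},\qquad\widetilde B_N\lesssim N^{1-s}.\tag{8}
$$

**Proposition 8.** There is a constant $N_*$ such that the following holds for $N_0\ge N_*$ and $N\ge N_0^2$. With $B=B_N(\theta)+B_N(\theta')$ and $\widetilde B=\widetilde B_N(\theta)+\widetilde B_N(\theta')$,
$$
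\|b-b'\|_K\lesssim\varepsilon_\alpha N^{\alpha+2}+\widetilde B,\qquad\|a-a'\|_K\lesssim\varepsilon_\alpha N^{\alpha+2}+B .
$$
If both parameters are isotropic, then $\|f-f'\|_K\lesssim\varepsilon_\alpha N^{\alpha+1}+B$.

*Proof.* Let $h=\chi\cdot(a-a',b-b')$. Then $|F|\lesssim|h|$ pointwise, and $h=\Gamma F$ by (6). Lemmas 4(c) and 7 give
$$
\|\Pi_Nh\|\lesssim\varepsilon_\alpha N^{\alpha+2}+N^{-1}\|h\|.\tag{9}
$$
We also have $\|h\|\le\|\Pi_Nh\|+\widetilde B$. For $N_*$ large, the last term of (9) can be absorbed, which gives
$$
\|h\|\lesssim\varepsilon_\alpha N^{\alpha+2}+\widetilde B.\tag{10}
$$
This proves the bound for $b$.

For the bound on $a$, insert (10) into (9). Then use $N^{-1}\widetilde B\le B$ and $\|\chi(a-a')\|\le\|\Pi_Nh\|+B$.

Now let both parameters be isotropic. Bounded Lipschitz functions are multipliers of $H^{-1}(\mathbb R^d)$. So Lemma 4(d) and (10) give
$$
\|h\|_{H^{-1}}\lesssim\|F\|_{H^{-1}}\lesssim\varepsilon_\alpha N^{\alpha+1}+B=:\kappa .
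$$
Splitting at frequency $N$ and using Lemma 4(b) also gives $\|\chi(\mu-\mu')\|\lesssim\varepsilon_\alpha N^\alpha+B\le\kappa$.

Put
$$
y=\mu f-\mu'f'=\mu(f-f')+f'(\mu-\mu'),\qquad z=\mu b-\mu'b'=\mu(b-b')+b'(\mu-\mu').
$$
The preceding bounds show that $\|\chi y\|_{H^{-1}}+\|\chi z\|_{H^{-1}}\lesssim\kappa$.

Since $\operatorname{div}(\mu v)=\operatorname{div}(\mu'v')=0$, we have $\Delta y=\operatorname{div}z$ in $O$. This elliptic equation gains one derivative. Take $\chi_0\in C_c^\infty(O)$ with $\chi_0=1$ on $K$ and $\chi=1$ near $\operatorname{supp}\chi_0$. Then
$$
(1-\Delta)(\chi_0y)=(\chi_0+\Delta\chi_0)y-2\operatorname{div}(y\nabla\chi_0)-\chi_0\operatorname{div}z .
$$
The right side has $H^{-2}$ norm $\lesssim\kappa$, so $\|\chi_0y\|\lesssim\kappa$. Since $\mu(f-f')=y-f'(\mu-\mu')$, the claim follows. ∎

**Proof of the inequalities in Theorem 3.** Take $\alpha=0$ and $N_0=N_*$, so that $\|\cdot\|_{(0)}$ is the $L^2$ norm. For $g\in L^2$, put $G=\sum_{k\ge0}P^k(g-\int g\mu)$. Then $\|G\|\lesssim\|g\|$, and the invariance of $\mu'$ gives
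$$
\int g(\mu'-\mu)=\int(G-PG)\mu'=\int\big((P'-P)G\big)\mu'.
$$
Thus $\|\mu-\mu'\|\lesssim\varepsilon$, and so $\varepsilon_0\lesssim\varepsilon$. Apply Proposition 8 and (8), and optimise over $N$. ∎

## 5. The estimators and proof of Theorem 1

From now on $\alpha=d/2$ and $N_0=(\log n)^2$. We may assume that $n$ is large. With $\mu_n=n^{-1}\sum_{i=1}^n\delta_{Y_{i-1}}$, define
$$
\mathcal D_n(\theta)=\sup_{\|u\|_{H^\ell}\le1}\|Z_n^\theta(u)\|_{(d/2)}+\|\mu_n-\mu\|_{(d/2)} .
$$

### 5.1 Concentration

**Lemma 9.** Let $\xi_1,\dots,\xi_m$, $m\le n$, be martingale differences in a real separable Hilbert space. Suppose that $\|\xi_i\|^2\le W$ and $\mathbb E[\langle\xi_i,z\rangle^2\mid\mathcal F_{i-1}]\le\|z\|^2$ for all $z$. Then
$$
\mathbb P\Big(\Big\|\sum_i\xi_i\Big\|^2>3nW\Big)\le\min\big\{3/W,\ e^{-\min(W,\sqrt n)/8}\big\}.
$$

*Proof.* Let $S_k$ be the partial sums, and let $\tau$ be the first $k$ with $\|S_k\|^2>3nW$. We have $\|S_k\|^2=\sum_{i\le k}\|\xi_i\|^2+2\sum_{i\le k}\langle S_{i-1},\xi_i\rangle$. So on $\{\tau\le m\}$,
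$$
\sum_{i\le\tau\wedge m}\langle S_{i-1},\xi_i\rangle>nW .
$$
This real martingale has increments bounded by $r=\sqrt{3n}\,W$ and predictable variation at most $V=3n^2W$. Chebyshev's inequality gives the first bound. Freedman's inequality [3] bounds the probability of exceeding $x$ by $\exp(-x^2/(2V+2rx/3))$, which gives the second. ∎

**Lemma 10.** There is a constant $C_*$ such that $\mathbb P_\theta(\mathcal D_n(\theta)\ge C_*n^{-1/2})\lesssim1/n$, uniformly over $\Theta_0$.

*Proof.* Fix $N\ge N_0$, and note that $\|\Pi_N\delta_x\|^2\lesssim N^d$.

*The residuals.* Let $k_y\in H^\ell(O)$ represent evaluation at $y$. These elements are uniformly bounded. In $L^2(\mathbb R^d;H^\ell(O))$, set
$$
\xi_i=\Pi_N\delta_{Y_{i-1}}\otimes\big(k_{Y_i}-\mathbb E[k_{Y_i}\mid Y_{i-1}]\big).
$$
Then
$$
\sup_{\|u\|_{H^\ell}\le1}\|\Pi_NZ_n^\theta(u)\|\le\frac1n\Big\|\sum_i\xi_i\Big\|,\qquad\|\xi_i\|^2\lesssim N^d,\qquad|\langle\xi_i,z\rangle|\lesssim\|(\Pi_Nz)(Y_{i-1})\|_{H^\ell}.
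$$
Given $Y_0,\dots,Y_{i-2}$, the variable $\xi_i$ is centred and $Y_{i-1}$ has a bounded density. The conditional second moment of $\langle\xi_i,z\rangle$ is therefore $\lesssim\|z\|^2$. After rescaling by a constant, Lemma 9 applies with $W=N^d$ to the even and the odd indices separately.

*The empirical measure.* Put
$$
G(x)=\delta_x-\mu+\sum_{k\ge1}(p_k(x,\cdot)-\mu).
$$
By Lemma 5(c), $G(x)-\delta_x$ is uniformly bounded in $L^2$. Since $G(x)-PG(x)=\delta_x-\mu$,
$$
n(\mu_n-\mu)=\sum_{i=1}^n\big(G(Y_i)-PG(Y_{i-1})\big)+G(Y_0)-G(Y_n).
$$
Apply $\Pi_N$. The last two terms have norm $\lesssim N^{d/2}$. The summands are martingale differences. Since $p_1$ is bounded, they satisfy the hypotheses of Lemma 9 with $W=N^d$ after rescaling.

*Union bound.* At scale $N$, both quantities are thus $\lesssim N^{d/2}n^{-1/2}$, except with probability
$$
\lesssim\min\{N^{-d},e^{-\min(N^d,\sqrt n)/8}\}.
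$$
It suffices to consider the scales $N=2^jN_0$. Use the exponential bound for the $O(\log n)$ scales with $N^d\le n$, and the bound $N^{-d}$ for the others. The sum is $O(1/n)$. ∎

### 5.2 Selection

Call $\theta'\in\Theta_0$ *feasible* if $\mathcal D_n(\theta')<C_*n^{-1/2}$.

Suppose that $\theta$ and $\theta'$ are both feasible and that $\|u\|_{H^\ell}\le1$. The function $r=(P-P')u$ is bounded in $H^\ell$, and
$$
r\mu=Z_n^{\theta'}(u)-Z_n^\theta(u)-r(\mu_n-\mu).
$$
Applying Lemma 4(b) with the multipliers $r$ and $1/\mu$, we obtain
$$
\varepsilon_{d/2}\lesssim n^{-1/2}.\tag{11}
$$

Each estimator is the relevant coefficient of a feasible $\theta'$ which, together with an integer $N\ge N_0^2$, minimises the following criterion to within a factor of two.

| Estimator | Criterion | Candidates |
|---|---|---|
| $\hat b$ | $\widetilde B_N(\theta')^2+N^{d+4}/n$ | feasible $\theta'$ |
| $\hat a$ | $B_N(\theta')^2+N^{d+4}/n$ | feasible $\theta'$ |
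| $\hat f$ | $B_N(\theta')^2+N^{d+2}/n$ | feasible isotropic $\theta'$ |

If there is no candidate, the estimator is $0$.

The choice can be made measurably. By Lemma 5(d), feasibility is an open condition in the norm topology of $H^{s_0}\times H^{s_0}\times H^{s_0-1}$, and the criteria are continuous. We may therefore take the first suitable pair $(\theta',N)$ in an enumeration, with $\theta'$ in a fixed countable dense subset of the relevant class.

Suppose the true $\theta$ is feasible, and let $(\hat\theta,\hat N)$ be the pair defining $\hat a$. For any integer $N\ge N_0^2$, apply Proposition 8 at frequency $\max(N,\hat N)$. By (11) and the monotonicity of $B_N$,
$$
\|\hat a-a\|_K^2\lesssim B_N(\theta)^2+\frac{N^{d+4}}n+B_{\hat N}(\hat\theta)^2+\frac{\hat N^{d+4}}n\le3\Big(B_N(\theta)^2+\frac{N^{d+4}}n\Big).
$$
The loss is always bounded, and $\theta$ is infeasible with probability $O(1/n)$. This gives the oracle inequality
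$$
\mathbb E\|\hat a-a\|_K^2\lesssim\inf_{N\in\mathbb N,\ N\ge(\log n)^4}\Big\{B_N(\theta)^2+\frac{N^{d+4}}n\Big\}.
$$
The same argument gives the corresponding inequalities for $\hat b$ and $\hat f$.

Finally, use (8). Take $N\asymp n^{1/(2s+4+d)}$ for $\hat a$, and $N\asymp n^{1/(2s+2+d)}$ for $\hat b$ and $\hat f$. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

### 6.1 The perturbations

Fix a nonzero $\psi\in C_c^\infty((0,1)^d)$. For large $N$, choose $m\asymp N^d$ disjoint cubes $x_i+N^{-1}(0,1)^d$ inside $K$. For $\omega\in\{0,1\}^m$, put
$$
\Psi_\omega=\sum_i\omega_i\psi(N(\cdot-x_i)).
$$
Disjointness of the supports and interpolation give $\|\Psi_\omega\|_{H^t}\lesssim N^t$ for each $t\ge0$.

For a small $\eta>0$, define two families of matrix fields, indexed by $\beta\in\{1,2\}$:
$$
h_\omega=\eta N^{-s-1}(\partial_1\Psi_\omega)I\quad(\beta=1),\qquad
h_\omega=\eta N^{-s-2}\begin{pmatrix}\partial_{22}\Psi_\omega&-\partial_{12}\Psi_\omega\\-\partial_{12}\Psi_\omega&\partial_{11}\Psi_\omega\end{pmatrix}\oplus0\quad(\beta=2).
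$$
The second family requires $d\ge2$. It consists of Airy stress fields, so $\operatorname{div}h_\omega=0$.

Let $\theta_\omega=(I+h_\omega,1/|O|,0)$. Its drift is $b_\omega=\operatorname{div}h_\omega$. Since $\|h_\omega\|_{H^s}\lesssim\eta$, these parameters belong to the family of Theorem 2 when $\eta$ is small.

If $\omega$ and $\omega'$ differ in at least $m/8$ places, then
$$
\|h_\omega-h_{\omega'}\|_K\gtrsim\eta N^{-s},\qquad\text{and, for }\beta=1,\quad\|b_\omega-b_{\omega'}\|_K\gtrsim\eta N^{1-s}.\tag{12}
$$

### 6.2 Their effect on the transition density

Let $P$ be the transition operator of $\theta_\omega$, and let $P'$ be that of the Neumann Laplacian, which corresponds to $\omega=0$.

**Lemma 11.** In the Hilbert–Schmidt norm, $\|P-P'\|_{HS}\lesssim\sigma:=\eta N^{-s-\beta}$.

*Proof.* Let $Q(u,\varphi)=\int h_\omega\nabla u\cdot\nabla\varphi$. We first show that
$$
|Q(u,\varphi)|\lesssim\sigma\|u\|_{H^{\ell+1}}\|\varphi\|_{H^2}.\tag{13}
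$$
For $\beta=1$, this follows from $Q(u,\varphi)=-\sigma\int\Psi_\omega\,\partial_1(\nabla u\cdot\nabla\varphi)$.

For $\beta=2$, the vanishing divergence gives $Q(u,\varphi)=-\int\varphi\,h_\omega:\nabla^2u$. Moving both derivatives off $\Psi_\omega$ bounds this by a constant times $\sigma\|\varphi\nabla^2u\|_{H^2}$. Now (3) applies with $t=\ell-1\ge2$ and gives (13).

Let $(\lambda_j,e_j)$ and $(\lambda_k',e_k')$ be orthonormal eigensystems of $-L$ and $-\Delta$ in $L^2(O)$. The weak eigenvalue equations and self-adjointness give
$$
(\lambda_j-\lambda_k')\langle e_j,e_k'\rangle=Q(e_j,e_k'),\qquad\langle(P-P')e_j,e_k'\rangle=(e^{-D\lambda_j}-e^{-D\lambda_k'})\langle e_j,e_k'\rangle .
$$
For $0\le x\le y$ we have $|e^{-Dx}-e^{-Dy}|\lesssim(y-x)e^{-Dx/2}/(1+y)$. So the pairs with $\lambda_j\le\lambda_k'$ contribute to $\|P-P'\|_{HS}^2$ at most a constant times
$$
\sum_je^{-D\lambda_j}\sum_kQ\big(e_j,(1-\Delta)^{-1}e_k'\big)^2\lesssim\sigma^2\sum_je^{-D\lambda_j}\|e_j\|_{H^{\ell+1}}^2 .
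$$
Here the inner sum is the squared norm of a linear functional on $L^2$, which we bounded using (13) and Lemma 5(a).

Lemma 5(b) with $t=D/4$ gives $\|e_j\|_{H^{\ell+1}}\lesssim e^{D\lambda_j/4}$. Moreover, $\sum_je^{-D\lambda_j/2}\lesssim1$, by $\lambda_j\ge\lambda_j'/2$ and Weyl's law. These pairs therefore contribute $O(\sigma^2)$.

The form $Q$ is symmetric, so the remaining pairs are handled by exchanging the two operators. ∎

### 6.3 Conclusion

The Neumann heat kernel at time $D$ is continuous and strictly positive on $\bar O\times\bar O$, so it is bounded below. All the $\theta_\omega$ have the same invariant law. The chain rule for relative entropy and the bound $\mathrm{KL}\le\chi^2$ give, for the laws of $(Y_0,\dots,Y_n)$,
$$
\mathrm{KL}(\mathbb P_\omega\,\|\,\mathbb P_0)\lesssim n\|P-P'\|_{HS}^2\lesssim\eta^2nN^{-2s-2\beta}.
$$
Take $N=\lceil n^{1/(2s+2\beta+d)}\rceil$. The right side is then $\lesssim\eta^2m$.

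By the Varshamov–Gilbert lemma, there are $J\ge2^{m/8}$ nonzero words at Hamming distance at least $m/8$ from one another and from $0$. For small $\eta$, their relative entropies are at most $(\log J)/16$. Fano's inequality [16, Theorem 2.5] then shows that, under one of these hypotheses, any estimator errs by at least half the minimal separation with probability bounded below.

By (12), the case $\beta=1$ gives part 1 of Theorem 2, and $\beta=2$ gives part 2. ∎

**Sharpness in Theorem 3.** Compare $\omega=(1,\dots,1)$ with $\omega=0$. Lemma 11 gives $\|P-P'\|_{L^2\to L^2}\lesssim N^{-s-\beta}$, while the coefficients are separated as in (12). Letting $N\to\infty$ rules out any larger exponent. ∎
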